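# Convergence of piecewise linear finite elements for Willmore, Helfrich and mean curvature flow of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove optimal-order convergence, on unstructured quasi-uniform meshes, of two basic piecewise linear methods for evolving closed surfaces. They are Dziuk's 1990 algorithm for mean curvature flow, and Dziuk's 2008 second order splitting for Willmore flow together with its Helfrich extension. The first converges on any compact interval of smooth existence when the time step is a large enough multiple of $h^2$. The second converges for a time independent of $h$, and afterwards for as long as its mesh stays regular. Adding a term of size $h^2$ to its mass form gives convergence on the whole interval.

## 1. Introduction

Elliott, Fritz and Hobbs [11] analysed linear fourth order equations on a fixed closed surface by splitting them into second order equations and using linear elements. Their main example is the second variation of the Willmore energy, which arises in biomembrane models. We treat the underlying nonlinear problem, in which the surface itself is the unknown.

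### 1.1 The schemes

Let $\Gamma_h\subset\mathbb R^3$ be a closed oriented triangulated surface with vertices $x=(x_i)$ and unit normal $n$. Let $\mathcal S$ be the space of continuous piecewise linear functions, with nodal interpolation $I_h$. Such functions are identified across surfaces by their nodal values. Unmarked integrals, $\nabla$ and $\operatorname{div}$ refer to $\Gamma_h$. For $\kappa\ge0$ put
$$m(f,g)=\int f\cdot g,\qquad a(f,g)=\int\nabla f:\nabla g,\qquad b=a+m,\qquad M=m+\kappa h^2a .$$

**Willmore and Helfrich flow.** For constants $H_0,\alpha,\beta$ let
$$\mathcal W(\Gamma)=\tfrac12\int_\Gamma(H-H_0)^2+\alpha\,\mathrm{Area}+\beta\,\mathrm{Vol}.$$
Second order splitting defines a curvature vector $y\in\mathcal S^3$ and a discrete energy by
$$m(y,\phi)=\int(H_0\,n\cdot\phi-\operatorname{div}\phi)\quad\forall\phi\in\mathcal S^3,\qquad \mathcal W_h(x)=\tfrac12m(y,y)+\alpha\,\mathrm{Area}+\beta\,\mathrm{Vol}.$$
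The scheme is the gradient flow
$$M(v,\phi)=-\mathcal W_h'(x)\phi\quad\forall\phi\in\mathcal S^3,\qquad v=\dot x. \tag{W}$$
For $\kappa=H_0=\alpha=\beta=0$ this is Dziuk's semidiscrete scheme [10]. Related schemes with spontaneous curvature appear in [3].

**Mean curvature flow.** Dziuk's algorithm [8] with time step $\tau$ is
$$m\big((x^{k+1}-x^k)/\tau,\phi\big)+a(x^{k+1},\phi)=0\quad\forall\phi\in\mathcal S^3, \tag{D}$$
with both forms taken on $\Gamma_h^k$. With $\tau=\kappa h^2$ and $v=(x^{k+1}-x^k)/\tau$, it reads $M(v,\phi)=-\int\operatorname{div}\phi$. So in (D) the term $\kappa h^2a$ belongs to the original algorithm.

### 1.2 Previous results

For Willmore flow with linear elements, Deckelnick and Dziuk proved error estimates for graphs [5] and curves [6]. For closed surfaces, Kovács, Li and Lubich [15] proved convergence of a different method, which evolves the normal and curvature as extra unknowns and needs degree at least 2; see also [13, 14]. I know of no convergence proof for (W) on closed surfaces, in any degree.

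For Dziuk's mean curvature flow method on closed surfaces, convergence is known for degree at least 6 (B. Li [16]) and at least 3 (Bai and Li [2]); see also [17]. With linear elements it is known for curves [9], and Bai [1] recently obtained the optimal $L^2$ rate for a stabilized version on curves. Y. Li proved convergence of the Barrett–Garcke–Nürnberg method for linear elements on curves [18] and for degree at least 6 on surfaces [19]. To my knowledge, convergence of (D) as proposed in 1990, with linear elements on closed surfaces, has remained open; compare [4, §4.7].

### 1.3 The result

Let $\Gamma(t)$, $0\le t\le T$, be a smooth family of closed connected embedded surfaces with signed distance $d$, positive outside. With $D$ the ambient gradient, define near $\Gamma(t)$
$$\nu=Dd,\quad \mathcal H=D^2d,\quad H=\operatorname{tr}\mathcal H,\quad \hat H=H-H_0,\quad V=-\partial_td,\quad \pi(X)=X-d\,\nu .$$
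For (D), assume $V=-H$ on $\Gamma(t)$. For (W), assume that $\Gamma(t)$ is the $L^2$ gradient flow of $\mathcal W$:
$$V=\Delta_\Gamma H+\hat H|\mathcal H|^2-(\tfrac12\hat H^2+\alpha)H-\beta .$$

A mesh is *$\theta$-regular* if every triangle has diameter at most $h/\theta$ and inradius at least $\theta h$.

Take any $\theta_0$-regular triangulation with vertices $\hat x_i\in\Gamma(0)$ that $\pi$ maps bijectively onto $\Gamma(0)$. On it, solve the linear problem $b(\hat e,\chi)=b(d,\chi)$ for all $\chi\in\mathcal S$, with $\hat e\in\mathcal S$. Start the scheme from $x_i(0)=\hat x_i-\hat e_i\nu(\hat x_i)$.

We write $\|\cdot\|$, $\|\cdot\|_p$ and $\|\cdot\|_{k,p}$ for the $L^2$, $L^p$ and $W^{k,p}$ norms.

**Theorem.** *There are $c_*,\theta>0$, depending only on the smooth flow and $\theta_0$, with the following property. Fix $\kappa\ge0$ for (W), or $\kappa>0$ and $\tau=\kappa h^2$ for (D). Put*
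$$T_\kappa=\min\{T,\;c_*(1+\kappa)^{1/8}\}.$$
*For all sufficiently small $h$, the following hold with $C$ independent of $h$.*

1. *The discrete solution exists on $[0,T_\kappa]$, its mesh is $\theta$-regular, and $\pi:\Gamma_h\to\Gamma(t)$ is a homeomorphism. At every time, or time level,*
$$\|d\|_{L^2(\Gamma_h)}\le Ch^2,\qquad \|n-\nu\|_{L^\infty(\Gamma_h)}\le Ch .$$

2. *For (W), moreover, $|\mathcal W_h-\mathcal W(\Gamma(t))|\le Ch^2$, $\|y+\hat H\nu\|\le Ch$, and*
$$\int_0^{T_\kappa}\Big(\|\nu\cdot y+\hat H\|^2+h^2\|v-V\nu\|^2\Big)dt\le Ch^4 .$$

3. *For any fixed $\theta'>0$, the same estimates hold on every interval $[0,T']\subset[0,T]$ on which the computed mesh is $\theta'$-regular. Then $C$ and the bound on $h$ also depend on $\theta'$.*

*In particular, for $\kappa\ge(T/c_*)^8$ both schemes converge on all of $[0,T]$, with no assumption on the computed solution.*

The rates in part 1 are those of linear interpolation. For small $\kappa$, including $\kappa=0$ in (W), I do not prove that the mesh stays regular beyond $T_\kappa$. Part 3 shows that mesh degeneration is the only possible obstruction. Time discretization of (W) is not treated.

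The main difficulty is the tangential velocity. It is only $O(h)$, so in unit time it may change the triangles by a fixed factor. Controlling the mesh therefore needs maximum norm bounds without logarithms.

As in Bai and Li [2], we measure the error by the distance to the exact surface. We subtract a flux integral from the discrete energy, an idea adapted from the calibrations of Fischer, Hensel, Laux and Simon [12]. A div–curl cancellation then gives the logarithm-free bounds. The relevance of $\tau\simeq h^2$ to tangential stability was observed for other schemes in [1, 18, 19].

## 2. Linear estimates

### 2.1 Conventions

Put $P=I-\nu\otimes\nu$, $P_h=I-n\otimes n$, $q=\nabla d=P_h\nu$ and $c=\nu\cdot n$. Then $\nu=q+cn$ and $1-c=|q|^2/(1+c)$. A subscript $i$ denotes the value at $x_i$. With nodal basis $\lambda_i$, we have $\nabla\phi=\sum\phi_i\otimes\nabla\lambda_i$.

Call $\Gamma_h$ *$(\theta,K)$-admissible* if it is $\theta$-regular, $\|d\|_{1,\infty}\le Kh$, $c>0$, and $\pi:\Gamma_h\to\Gamma$ has degree one. The last two conditions persist under continuous deformations that preserve the first two. All surfaces below are admissible.

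Constants in $\lesssim$, $O(\cdot)$ and $C$ may depend on the flow, $\theta$ and $K$. Dependence on $\kappa$ is marked by a subscript. We always take $h\le h_0(\theta,K,\kappa)$ and use inverse inequalities freely. In pointwise bounds, $|\chi|$ denotes the maximum of a finite element function over the triangle in question.

Both $\pi$ and the map $\sum\lambda_ix_i\mapsto\pi(\sum\lambda_i\pi(x_i))$ are orientation-preserving diffeomorphisms on each triangle. They are thus branched coverings of degree one, hence homeomorphisms. We identify $\Gamma_h$ with $\Gamma$ through the second map. Then $\mathcal S$ becomes the usual lifted finite element space, and area elements and gradients change by factors $1+O(h)$ and $I+O(h)$. Negative, second order and Hölder norms are taken on $\Gamma$, with $W^{-k,p}=(W^{k,p'})^*$.

We use two known results. Their constants depend only on the exponents, the mesh regularity and bounds for derivatives of $d$, so they are uniform in $t$.

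* **Ritz stability** ([11, Lemmas 5.1 and 5.3]; see also [7, 20]). Let $b_\Gamma$ be the form $b$ on $\Gamma$. Its Ritz projection onto the lifted space is bounded in $W^{1,p}$ for $1<p\le\infty$, uniformly in $h$. For $1<p<\infty$, $b_\Gamma$ satisfies a uniform discrete inf-sup condition in $W^{1,p}\times W^{1,p'}$.
* **Hölder–Zygmund spaces** [21, Ch. 13, §8]. Write $C^r=B^r_{\infty,\infty}(\Gamma)$. Smooth differential operators of order $k$ map $C^r$ to $C^{r-k}$, and $(1-\Delta_\Gamma)^{-1}$ maps $C^r$ to $C^{r+2}$. Also $W^{-k,\infty}\subset C^{-k}$, and the usual interpolation inequalities in $r$ hold.

Let $R$ be the $b$-orthogonal projection onto $\mathcal S$, and define $A:\mathcal S\to\mathcal S$ by $m(A\chi,\cdot)=b(\chi,\cdot)$. We split the distance on $\Gamma_h$ as
$$d=e+f,\qquad e=Rd .$$

Put $N\chi=I_h(\chi\nu)$, and call $\phi\in\mathcal S^3$ *tangential* if $\phi_i\cdot\nu_i=0$ for all $i$. On each triangle the unit vectors $n,\nu,\nu_i$ differ by $O(h)$. Hence, for tangential $\phi$ and $\chi\in\mathcal S$,
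$$\begin{gathered}|\nu\cdot\phi|+|n\cdot\phi|\lesssim h|\phi|,\qquad|\nabla(\nu\cdot\phi)|\lesssim h(|\phi|+|\nabla\phi|),\qquad |P_h\nabla N\chi|\lesssim|\chi|,\\ |n\cdot N\chi-\chi|+|\nu\cdot N\chi-\chi|+h|\nabla(\nu\cdot N\chi-\chi)|\lesssim h^2|\chi| .\end{gathered}\tag{1}$$

Let $\delta_\phi$ denote differentiation when the vertices move with velocity $\phi\in\mathcal S^3$ at fixed $t$. Put $\delta^+_\phi=\partial_t+\delta_\phi$. If $\chi$ has fixed nodal values, either derivative of $a(g,\chi)$ equals
$$a(\dot g,\chi)+\int\mathcal T(\phi,g)\cdot\nabla\chi,\qquad \mathcal T(\phi,g)=P_h(\operatorname{div}\phi-\nabla\phi-\nabla\phi^T)\nabla g, \tag{2}$$
where $\dot g$ is the material derivative. Note that $|\mathcal T(\phi,g)|\lesssim|P_h\nabla\phi||\nabla g|$. By (1),
$$\delta_{N\eta}\,a(d,\chi)=a(\eta,\chi)+O(\|\eta\|\|\chi\|)\qquad(\eta,\chi\in\mathcal S). \tag{3}$$

### 2.2 Three lemmas

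**Lemma 1.** *The projection $R$ is bounded in $W^{1,\infty}$, with a bound independent of $K$. If $\chi\in\mathcal S$ and $b(\chi,\cdot)=\ell$ on $\mathcal S$, then:*

*(a) $\|\chi\|_{1,p}+h^{2/p}\|\chi\|_{1,\infty}\lesssim\|\ell\|_{-1,p}$ for $2\le p<\infty$. In particular, the left side and $\|\chi\|_\infty$ are $\lesssim\|A\chi\|$.*

*(b) $\|\chi\|_{1,\infty}\lesssim h^{-1/2}\|\ell\|_{C^{-3/2}}+h^{1/2}\|\ell\|_{-1,4}$.*

*(c) $|\int F\cdot\nabla\chi|\lesssim(\|F\|_{-1,2}+h\|F\|)\|A\chi\|$ for every vector field $F\in L^2$.*

*Proof.* The inf-sup condition survives an $O(h)$ perturbation of the form, which gives (a). By (a) with $p=4$, the Ritz projections of $g$ for $b$ and $b_\Gamma$ differ by $O(h^{1/2}\|g\|_{1,\infty})$ in $W^{1,\infty}$. This proves the first assertion for small $h$.

For (b), let $\psi=(1-\Delta_\Gamma)^{-1}\ell$. Let $\tilde\psi$ be the continuous piecewise quadratic function on $\Gamma_h$ with the same vertex values and edge means as $\psi$. Then $\|\tilde\psi\|_{1,\infty}\lesssim h^{-1/2}\|\psi\|_{C^{1/2}}$. Integration by parts on each triangle gives $a(\psi-\tilde\psi,\cdot)=0$ on $\mathcal S$. So (a) yields
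$$\|\chi-R\tilde\psi\|_{1,\infty}\lesssim h^{-1/2}\big(h\|\psi\|_{1,4}+\|\psi-\tilde\psi\|_\infty\big).$$
Stability of $R$ and elliptic regularity give (b).

For (c), solve $b_\Gamma(\psi,\cdot)=m(A\chi,\cdot)$ on $H^1(\Gamma)$. Regularity and Strang's lemma give $\|\psi\|_{2,2}+h^{-1}\|\psi-\chi\|_{1,2}\lesssim\|A\chi\|$. Now replace $\nabla\chi$ by $\nabla_\Gamma\psi$. ∎

**Lemma 2.** *There is $K_\theta$, independent of $K$, such that*
$$\|f\|_{1,\infty}\le K_\theta h,\qquad\|f\|\lesssim h^2,\qquad\|f\|_{C^{1/2}}\lesssim h^{3/2}. \tag{4}$$
*Moreover, for all $\phi\in\mathcal S^3$ and $p\in\{2,\infty\}$,*
$$\|\mathcal T(\phi,f)\|_{-1,p}\lesssim h\|\phi\|_p . \tag{5}$$

*Proof.* The first bound follows from $f=(1-R)(d-I_hd)$. For smooth $\psi$,
$$b_\Gamma(f,\psi)=b(f,\psi-I_h\psi)+O(h^2\|\psi\|_{1,1})=O(h^2\|\psi\|_{2,1}).$$
Thus $(1-\Delta_\Gamma)f$ is $O(h^2)$ in $W^{-2,\infty}$ and $O(h)$ in $W^{-1,\infty}$. Regularity and interpolation give (4).

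For (5), test with a smooth vector field $G$. The field $\mathcal T(\phi,f)$ is tangent to $\Gamma_h$ and is $O(|\phi|)$. At a cost of $O(h\|\phi\|_p\|G\|_{p'})$, we may therefore assume that $G$ is tangent to $\Gamma$ and pass freely between the two surfaces. The integrand becomes
$$\nabla f\cdot\big(G\operatorname{div}\phi-(\nabla\phi)G\big)-G\cdot(\nabla\phi)\nabla f .$$

Consider the first term on $\Gamma$. The normal part of $\phi$ contributes $O(h|\phi||G|)$. For tangent fields, in covariant notation,
$$G\operatorname{div}\phi-\nabla_G\phi+\nabla_\phi G-\phi\operatorname{div}G$$
is a rotated gradient of the scalar $G\wedge\phi$, and hence is $L^2$-orthogonal to $\nabla f$. So the first term integrates to $O(h\|\phi\|_p\|G\|_{1,p'})$.

Up to the same error, the second term integrates to $-a(f,\phi\cdot G)$. Let $J_h$ be the Clément operator and put $\chi=I_h(\phi\cdot J_hG)$. Local approximation and inverse estimates give
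$$\|\nabla(\phi\cdot G-\chi)\|_1+\|\chi\|_1\lesssim\|\phi\|_p\|G\|_{1,p'} .$$
Since $a(f,\chi)=-m(f,\chi)$ and $\|f\|_{1,\infty}\lesssim h$, (5) follows. ∎

**Lemma 3.** *Let $w$ be tangential, with $|M(w,\phi)|\le\gamma\|\phi\|_1$ for all tangential $\phi$. Then*
$$\|w\|_\infty\lesssim(1+\kappa)^{1/8}\gamma,\qquad h\|w\|_{1,\infty}\lesssim(1+\kappa)^{-1/8}\gamma .$$

*Proof.* First let $w$ be scalar, with the hypothesis holding for all scalar test functions. Put $\rho^2=(1+\kappa)h^2\le1$. Fix a vertex $x_0$, and let $\omega=\exp(-\varepsilon\operatorname{dist}(\cdot,x_0)/\rho)$ and $\tilde w=I_h(\omega w)$.

The matrix of $M$ is symmetric, couples only neighbours, and has entries $O(\rho^2)$. Hence
$$M(w,I_h(\omega^2w))-M(\tilde w,\tilde w)=\tfrac12\sum_{i,j} M_{ij}(\omega_i-\omega_j)^2w_iw_j=O(\varepsilon^2\|\tilde w\|^2).$$
For fixed small $\varepsilon$ this gives
$$\|\tilde w\|^2+\rho^2\|\nabla\tilde w\|^2\lesssim\gamma\|\omega\|\|\tilde w\|\lesssim\gamma\rho\|\tilde w\|.$$
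By the Gagliardo–Nirenberg inequality,
$$|w(x_0)|\lesssim h^{-1/4}\|\tilde w\|_8\lesssim h^{-1/4}\|\tilde w\|^{1/4}\|\tilde w\|_{1,2}^{3/4}\lesssim\gamma(\rho/h)^{1/4}.$$
This is the first bound. For $\kappa\le1$ it implies the second.

Let $\kappa\ge1$, $g=Aw$ and $\ell=m(g,\cdot)$. On $\mathcal S$ we have $|\ell(\chi)|\lesssim\kappa^{-7/8}h^{-2}\gamma\|\chi\|_1$. The first bound with $\kappa=0$ therefore gives $\|g\|_\infty\lesssim\kappa^{-7/8}h^{-2}\gamma$. For smooth $\psi$, inverse inequalities and integration by parts on $\Gamma$ give
$$\ell(\psi)=m(g,\psi-I_h\psi)+b(w,I_h\psi-\psi)+b(w,\psi)=O(\|w\|_\infty\|\psi\|_{2,1}).$$
By interpolation,
$$\|\ell\|_{C^{-3/2}}\lesssim\|w\|_\infty^{3/4}\|g\|_\infty^{1/4}\lesssim\kappa^{-1/8}h^{-1/2}\gamma,\qquad\|\ell\|_{-1,4}\lesssim\|w\|_\infty^{1/2}\|g\|_\infty^{1/2}\lesssim\kappa^{-3/8}h^{-1}\gamma .$$
Lemma 1(b) gives the second bound.

For tangential $w$ we have $|M(w,N\chi)|\le C_\kappa h\|w\|_\infty\|\chi\|_1$. Apply the scalar result to each component, with $C\gamma+C_\kappa h\|w\|_\infty$ in place of $\gamma$. The first bound shows that the added term is at most $\gamma$ for small $h$. ∎

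## 3. Moving polyhedra

Decompose the velocity of an admissible surface as
$$v=I_h(V\nu)+Ns+w,\qquad s\in\mathcal S,\quad w\text{ tangential}.$$

**Lemma 4.** *For every admissible motion, $\|\dot e-s\|+\|\dot f\|\lesssim\varrho:=h^2+h\|w\|+h\|s\|$.*

*Proof.* We have $\dot d=\nu\cdot v-V$ and $s=I_h\dot d$. By (1), $g=\dot d-s$ satisfies $\|g\|+h\|\nabla g\|\lesssim\varrho$. Hence also $\|\nabla g\|_{-1,2}\lesssim\varrho$. Differentiating $b(f,\chi)=0$ gives
$$b(\dot e-s,\chi)=b(g,\chi)+\int\mathcal T(v,f)\cdot\nabla\chi+\int f\chi\operatorname{div}v .$$

The field $\mathcal T(I_h(V\nu),f)$ is a smooth matrix times $\nabla_\Gamma f$, up to $O(h^2)$. Also $|\mathcal T(Ns,f)|\lesssim h|s|$. With (4) and (5), this gives
$$\|\mathcal T(v,f)\|_{-1,2}+h\|\mathcal T(v,f)\|\lesssim\varrho.$$
Moreover $\|f\|\|\operatorname{div}v\|\lesssim\varrho$. Lemma 1(a,c) now yields $|b(\dot e-s,\chi)|\lesssim\varrho\|A\chi\|$. Choose $A\chi=\dot e-s$. Finally, $\dot f=g+s-\dot e$. ∎

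**Lemma 5.** *For $\chi\in\mathcal S$,*
$$M(v,N\chi)=m(V,\chi)+M(s,\chi)+O_\kappa\big(h^2+h\|w\|+h^2\|s\|\big)\|\chi\| . \tag{6}$$
*If $|M(v,\phi)|\le\int g|\phi|$ for all tangential $\phi$, where $g\ge0$, then*
$$\begin{gathered}\|w\|\lesssim_\kappa h+\|g\|+h\|s\|,\qquad\|w\|_\infty\lesssim_\kappa h+\|g\|_\infty+\|s\|,\\ h\|w\|_{1,\infty}\le C(1+\kappa)^{-1/8}(h+\|g\|_\infty)+C_\kappa(h^2+\|s\|).\end{gathered}\tag{7}$$

*Proof.* For neighbouring vertices, $\nu_i\cdot\nu_j=1+O(h^2)$, and $\nu_i\cdot\phi_j=O(h|\phi_j|)$ if $\phi$ is tangential. Integration by parts on $\Gamma$ gives $|a(I_h(V\nu),\phi)|\lesssim\|\phi\|_1$ for all $\phi\in\mathcal S^3$. These facts prove (6).

Splitting an arbitrary $\phi\in\mathcal S^3$ into its tangential and normal parts, they also give
$$|M(w,\phi)|\le\int\big(C(h+g)+C_\kappa(h^2+h|s|+h|w|)\big)|\phi| .$$
The term $h|w|$ is absent for tangential $\phi$. Take $\phi=w$ for the first bound in (7). For the other two, use Lemma 3 and $h\|s\|_\infty\lesssim\|s\|$. ∎

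**Lemma 6.** *The initial surface is admissible for some constants depending only on $\theta_0$ and $\Gamma(0)$. It satisfies $\|Ae(0)\|\lesssim h^2$.*

*Proof.* On the inscribed triangulation, $|d|+h|\nabla d|\lesssim h^2$. By (4), $\|\hat e\|\lesssim h^2$ and $\|\hat e\|_{1,\infty}\lesssim h$. So all surfaces $\hat x-rN\hat e$, $0\le r\le1$, are admissible. By (2) and (3),
$$\partial_r\,a(d,\chi)=-a(\hat e,\chi)+O(h^2\|\chi\|),\qquad\partial_r\,a(\hat e,\chi)=O(h^2\|\chi\|).$$
At $r=0$ we have $a(d-\hat e,\chi)=-m(f,\chi)=O(h^2\|\chi\|)$. Hence at $r=1$ we have $a(d,\chi)=O(h^2\|\chi\|)$ and $\|d\|\lesssim h^2$. Since $m(Ae,\chi)=b(d,\chi)$, the claim follows. ∎

**Lemma 7.** *There are $\theta,\varepsilon_0>0$, depending only on the flow and $\theta_0$, with the following property. Suppose a $(\theta/2,K)$-admissible motion starts at $x(0)$ and satisfies $\int_0^t\|w\|_{1,\infty}\le\varepsilon_0$. Then, for small $h$, its mesh is $2\theta$-regular at time $t$.*

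*Proof.* Let $\Phi_t:\Gamma(0)\to\Gamma(t)$ be the flow of $V\nu$. Put $\Psi=\Phi_t^{-1}\circ\pi$ and $z_i=\Psi(x_i,t)$, so that $z_i(0)=\hat x_i$.

For neighbouring vertices, admissibility gives $x_i-x_j=\Phi_t(z_i)-\Phi_t(z_j)+O(h^2)$. We can therefore choose $\theta$ so that $\theta_0/2$-regularity of the mesh $(z_i)$ implies $2\theta$-regularity of $(x_i)$ for small $h$.

The map $\Psi$ is constant along normals, and $\partial_t\Psi=0$ on $\Gamma(t)$. Thus $\dot z_i=(dG)(x_i)+D\Psi(x_i)w_i$ with $G$ smooth. It follows that
$$|\dot z_i-\dot z_j|\le C_0\theta^{-1}h\,(Kh+\|w\|_{1,\infty}),$$
where $C_0$ depends only on the flow. For small $\varepsilon_0$, the mesh $(z_i)$ stays $\theta_0/2$-regular. ∎

From now on $\theta$ is the constant of Lemma 7, and $K=K_{\theta/2}+1$. For part 3 of the Theorem, replace $\theta$ by $\theta'$ and omit the use of Lemma 7.

## 4. Mean curvature flow

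Let $\phi$ be a Lipschitz vector field on $\Gamma_h$. Stokes' theorem for $\nu\times\phi$ gives
$$\int\big(c\operatorname{div}\phi-n\cdot(\nabla\phi)q+n\cdot\mathcal H\phi-H\phi\cdot n\big)=0 .$$
Insert $n=(\nu-q)/c$ in the two middle terms and use $\mathcal H\nu=0$. This yields the exact identity
$$\int\operatorname{div}\phi=\int\Big(H\phi\cdot n+\frac{q\cdot\nabla(\nu\cdot\phi)}c+\Theta:\nabla\phi\Big),\qquad\Theta=(1-c)P_h-\frac{q\otimes q}c . \tag{8}$$
By (1), for $\chi\in\mathcal S$ and tangential $\phi$,
$$\int\operatorname{div}N\chi=m(H,\chi)+a(d,\chi)+O(h^2\|\chi\|_1),\qquad\int\operatorname{div}\phi=O(h\|\phi\|_1). \tag{9}$$

*Proof of the Theorem for (D).* Assume inductively that, at all levels up to $k$, the surface is $(\theta,K)$-admissible and $\|Ae\|\le h^{5/4}$. Lemmas 6, 7, 1(a) and 2 give this at level 0.

At these levels, (9) shows that Lemma 5 applies with $g=Ch$. Since $H+V=O(|d|)$, equations (6), (7) and (9) give
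$$M(s,\chi)+b(e,\chi)=O_\kappa(h^2+\|e\|+h^2\|s\|)\|\chi\| . \tag{10}$$
Taking $\chi=s$ gives $\|s\|\lesssim_\kappa h^{5/4}$. Then (7) gives
$$\|w\|_\infty\lesssim_\kappa h,\qquad\|w\|_{1,\infty}\le C(1+\kappa)^{-1/8}+C_\kappa h^{1/4}. \tag{11}$$

Move the vertices linearly during each step. Since $\tau\|v\|_{1,\infty}\lesssim_\kappa h^{5/4}$, this motion is $(\theta/2,2K)$-admissible up to level $k+1$. Within a step, the nodal values of $s$ and $w$ change by $O_\kappa(\tau)$, and $\|P_h\nabla v\|_\infty\lesssim_\kappa1$. So the forms $m$ and $b$ change by factors $1+O_\kappa(\tau)$.

Lemma 4 gives $\|(e^{k+1}-e^k)/\tau-s^k\|\lesssim_\kappa h^2$. As $M=m+\tau a$, equation (10) becomes
$$\frac{e^{k+1}-e^k}\tau+A_ke^{k+1}=g^k,\qquad\|g^k\|\lesssim_\kappa h^2+\|e^k\|, \tag{12}$$
where $A_k$ is the operator $A$ at level $k$. The same holds at all earlier steps.

Write $\|\cdot\|_b$ for the norm of $b$. Testing (12) with $A_ke^{k+1}$ gives $\|e^{k+1}\|_b^2\le\|e^k\|_b^2+\tau\|g^k\|^2$ on $\Gamma_h^k$. By the discrete Gronwall lemma, $\|e^j\|_{1,2}\lesssim_\kappa h^2$ for $j\le k+1$. Hence $\|g^k\|_b\lesssim_\kappa h$.

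Put $\eta^k=A_ke^k$ and $\tilde\eta=A_ke^{k+1}$. Apply $A_k$ to (12) and test with $\tilde\eta$:
$$\|\tilde\eta\|^2+\tau\|\tilde\eta\|_b^2\le\|\eta^k\|^2+C_\kappa\tau h^2 .$$
In addition,
$$\|\tilde\eta\|^2=b(e^{k+1},\tilde\eta)\le h\|\tilde\eta\|_b^2+C_\kappa h^3.$$
Changing the forms from level $k$ to level $k+1$ gives
$$\|\eta^{k+1}\|\le(1+C_\kappa\tau)\|\tilde\eta\|+C_\kappa\tau h^{-1}\|e^{k+1}\|_{1,2}.$$
For small $h$, these three inequalities imply
$$\Big(1+\frac\tau{2h}\Big)\|\eta^{k+1}\|^2\le\|\eta^k\|^2+C_\kappa\tau h^2 .$$
Thus $\|\eta^{k+1}\|\lesssim_\kappa h^{3/2}$. Lemma 1(a) gives $\|e^{k+1}\|_{1,\infty}=o(h)$, so $\|d\|_{1,\infty}\le Kh$ at level $k+1$.

By (11), Lemma 7 applies whenever $(k+1)\tau\le T_\kappa$, provided $c_*\le\varepsilon_0/(2C)$. This closes the induction. Finally, $\|d\|\le\|e\|+\|f\|\lesssim_\kappa h^2$ and $|n-\nu|\lesssim|q|\lesssim h$. ∎

The constants are uniform for $0<\kappa\le1$. Letting $\tau\to0$ at fixed $h$ therefore gives part 1, with $\kappa=0$, for Dziuk's semidiscrete mean curvature flow as well.

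## 5. Structure of the discrete bending energy

### 5.1 Counting orders

We need to differentiate remainder terms, so we record their algebraic form. On a triangle write $X=\sum\lambda_ix_i$, and let $\zeta$ be a tangential field.

A *coefficient* is a smooth function, independent of $h$, of $t$, the three vertices, the $\lambda_i$ and $n$. Give order $1$ to the components of $x_i-X$, $q$ and $\zeta_i$. Give order $-1$ to those of $\nabla\lambda_i$.

The symbol $[k]$ denotes a finite sum of products of a coefficient and such factors, each product having total order at least $k$. If $\|\zeta\|_\infty\lesssim h$, then $[k]=O(h^k)$. For smooth $g$, Taylor's formula with integral remainder gives
$$g_i-g=[1],\qquad I_hg-g=[2],\qquad\nabla(I_hg-g)=[1].$$

When differentiating, we write $\zeta_i=P_i\bar\zeta_i$ and hold $\bar\zeta_i$ fixed. The matrix $P_i$ is a coefficient. With $\mathcal A=(n\otimes n)\nabla\phi-\nabla\phi^T$, the derivatives of the other factors are
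$$\dot n=-\nabla\phi^Tn,\qquad(x_i-X)^{\boldsymbol\cdot}=\nabla\phi\,(x_i-X),\qquad(\nabla\lambda_i)^{\boldsymbol\cdot}=\mathcal A\nabla\lambda_i,\qquad\dot q=\nabla\dot d+\mathcal Aq .$$

Write $[k](\cdots)$ for a linear combination of the listed entries with factors $[k]$. Taylor's formula gives $\nabla(\dot d-I_h\dot d)=[1](1,\phi,\nabla\phi)$. Let $E=[k]$, and let $E_q=[k-1]$ be its formal derivative with respect to the factor $q$. The product rule gives
$$\delta^+_\phi\int E=\int E_q\cdot\nabla I_h(\nu\cdot\phi-V)+\int[k](1,\phi,\nabla\phi). \tag{13}$$
The same formula holds for $\delta_\phi$, with $V$ and the entry $1$ omitted.

Let $x^*=x-Ne$. Since $\|e\|_{1,\infty}\lesssim h$, the segment from $x$ to $x^*$ is admissible, with changed constants. The values $\nu_i$ and $V_i$ are constant along it. Let $\zeta,\zeta^*$ be tangential and $O(h)$. Integrating the same pointwise derivatives along the segment shows that, for $E=[k]$,
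$$\big|(E\,dA)(x,\zeta)-(E\,dA)(x^*,\zeta^*)\big|\lesssim h^{k-1}\big(|e|+|\nabla e|+|\zeta-\zeta^*|\big)\,dA . \tag{14}$$

### 5.2 Expansion of the energy

We have $\mathcal W_h(x)=\max_{y\in\mathcal S^3}L(x,y)$, where
$$L(x,y)=\int\big(-\operatorname{div}y+H_0\,y\cdot n-\tfrac12|y|^2+\alpha\big)+\beta\,\mathrm{Vol}.$$
Put $Y=-\hat H\nu$. Write an arbitrary $y\in\mathcal S^3$ as
$$y=I_hY+Nu+\zeta,\qquad u\in\mathcal S,\quad\zeta\text{ tangential}.$$
Define
$$\xi=(\tfrac12\hat H^2+\alpha)\nu-P\,DH+\tfrac\beta3X,\qquad B=(\tfrac12\hat H^2+\alpha+H_0\hat H-2|\mathcal H|^2)I-2\hat H\mathcal H .$$
Since $\partial_\nu H=-|\mathcal H|^2$, the ambient divergence of $\xi$ equals $-V$ on $\Gamma(t)$. The first variation formula for a flux therefore gives
$$\delta_\phi\int\xi\cdot n=\int\big(-V+O(|d|)\big)\,\phi\cdot n . \tag{15}$$

**Lemma 8.** *Put $\psi_0=\nu\cdot(I_hY-Y+\zeta)$. Then $\psi_0=[2]$ and $\nabla\psi_0=[1]$, with no factor $q$ in either. Moreover,*
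$$\mathcal L:=L-\int\xi\cdot n=-a(d,u)-\tfrac12\|u\|^2+R_0(x,\zeta,t)+R_1,$$
*where*
$$R_0=\int\Big(\tfrac12q\cdot Bq+\hat Hq\cdot\zeta-q\cdot\nabla\psi_0-\tfrac12|q|^2\operatorname{div}\zeta+q\cdot(\nabla\zeta)q-\tfrac12|\zeta|^2+[3]\Big),$$
$$R_1=\int\Big(\sum_i[2]u_i+\sum_{i,j}[2]u_iu_j\Big).$$
*The sums run over the vertices of each triangle.*

*Proof.* The claims about $\psi_0$ follow from $\nu\cdot\zeta=\sum\lambda_i(\nu-\nu_i)\cdot\zeta_i$.

We have $-\operatorname{div}Y=q\cdot DH+\hat H(H-c^{-2}q\cdot\mathcal Hq)$ and $Pn=-Pq/c$. So the density of $L(x,Y)-\int\xi\cdot n$ is
$$(1-c)(\tfrac12\hat H^2+\alpha+H_0\hat H)+(1-c^{-1})\,q\cdot DH-\frac{|q|^2|\mathcal H|^2}c-\frac{\hat H\,q\cdot\mathcal Hq}{c^2},$$
which equals $\frac12q\cdot Bq+[3]$. For $z=y-Y$, identity (8) gives
$$L(x,y)-L(x,Y)=-\int\Big(\hat Hz\cdot(n-\nu)+\frac{q\cdot\nabla(\nu\cdot z)}c+\Theta:\nabla z+\tfrac12|z|^2\Big).$$
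Here $n-\nu=-q+[2]$ and $\Theta=\frac12|q|^2P_h-q\otimes q+[4]$. Setting $u=0$ yields $R_0$.

For the terms containing $u$, use $\Theta=P_h\Theta$ together with
$$\nu_i\cdot(n-\nu)=[2],\qquad P_h\nu_i=[1],\qquad\nu_i\cdot\zeta=[2],\qquad\nu_i\cdot\nu_j=1+[2],$$
$$\nu\cdot Nu=u-\tfrac12\sum\lambda_iu_i|\nu-\nu_i|^2 .$$
These give $-a(d,u)-\frac12\|u\|^2+R_1$. ∎

For the Willmore energy, $B+H^2I=(\frac32H^2-2|\mathcal H|^2)I-2H\mathcal H$. This is the gradient coefficient of the second variation studied in [11, §6.2].

### 5.3 The curvature equations

For the rest of this section, assume $\|Ae\|\le h$ and let $y$ be the maximizer.

**Lemma 9.** *We have $\|u\|+\|\zeta\|_\infty\lesssim h$ and $\|u\|_\infty\lesssim1$. Moreover,*
$$|a(d,\chi)+m(u,\chi)|\lesssim h^2\|\chi\|_1,\qquad\|Ae+u\|\lesssim h^2+\|e\|, \tag{16}$$
$$\|\zeta-\hat Hq\|_{-1,p}\lesssim h^2+h\|u\|_p\qquad(p=2,\infty). \tag{17}$$

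*Proof.* As a polynomial in $(u,\zeta)$, $\mathcal L$ has quadratic part $-\frac12\|Nu+\zeta\|^2$. Its linear part is $-a(d,u)+O(h^2\|u\|_1+h\|\zeta\|_1)$. Since $a(d,u)=m(Ae-d,u)$, the maximizer satisfies $\|u\|+\|\zeta\|\lesssim h$. Hence $\|u\|_\infty\lesssim1$.

Stationarity in $\zeta$ gives $|m(\zeta,\phi)|\lesssim h\|\phi\|_1$ for tangential $\phi$. Lemma 3 with $\kappa=0$ yields $\|\zeta\|_\infty\lesssim h$. Stationarity in $u$ now gives (16).

By Lemma 8 and (1), stationarity in $\zeta$ also gives
$$|m(\zeta-\hat Hq,\phi)|\lesssim\int(h^2+h|u|)(|\phi|+|\nabla\phi|)$$
for tangential $\phi$. The same bound holds for $\phi=N\chi$, because $\nu_i\cdot(\zeta-\hat Hq)=O(h^2)$. To test with a general field $G$, take $\phi=J_hG$ and use $\|G-J_hG\|_{p'}\lesssim h\|G\|_{1,p'}$. This proves (17). ∎

### 5.4 The velocity equations

By stationarity in $y$, scheme (W) reads
$$M(v,\phi)+\delta_\phi\int\xi\cdot n+\delta_\phi\mathcal L=0, \tag{18}$$
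where $u$ and $\bar\zeta$ are held fixed in the derivative.

**Tangential test functions.** Let $\phi=\lambda_i\phi_i$ be tangential. By (9),
$$\int u^2\operatorname{div}\phi=u_i^2\int\operatorname{div}\phi+\int(u^2-u_i^2)\operatorname{div}\phi=O\Big(\int(h+|\nabla u|)|\phi|\Big).$$
By (1) and (2), $\delta_\phi a(d,u)=O(\int|\nabla u||\phi|)$. By (13) and (15), the remaining variations are $O(h\|\phi\|_1)$. Summing over vertices, we find that
$$\text{the bounds (7) hold with } g=C(h+|\nabla u|). \tag{19}$$
In particular, $h\|w\|\lesssim_\kappa h^2+\|u\|+h^2\|s\|$.

**Normal test functions.** By (6), (15) and (18),
$$-\delta_{N\chi}\mathcal L=M(s,\chi)+O_\kappa\big(h^2+\|e\|+h\|w\|+h^2\|s\|\big)\|\chi\| . \tag{20}$$
The variations of $\|u\|^2$ and $R_1$ in the direction $N\chi$ are $O(\|u\|\|\chi\|)$. Use (3) for $a(d,u)$ and (13) for $R_0$. This gives
$$a(u,\chi)=M(s,\chi)+\int F\cdot\nabla\chi+O(h^2\|\chi\|_{1,1})+O_\kappa\big(h^2+\|e\|+\|u\|+h^2\|s\|\big)\|\chi\|, \tag{21}$$
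where $F=Bq+\hat H\zeta-\nabla\psi_0-\mathcal T(\zeta,d)$.

The field $F$ is only $O(h)$ pointwise, but it is smaller in weak norms. Split $F=F_0+F_1$, with
$$F_0=(B+\hat H^2)\nabla f+\hat H(\zeta-\hat Hq)-\nabla\psi_0-\mathcal T(\zeta,f),\qquad|F_1|\lesssim|\nabla e| .$$
By (4), the first term of $F_0$ is $O(h^2)$ in $W^{-1,2}$ and $O(h^{3/2})$ in $C^{-1/2}$. By (17), $\psi_0=O(h^2)$ and (5), the other terms are $O(h^2+h\|u\|_p)$ in $W^{-1,p}$ for $p=2,\infty$. Interpolating between $W^{-1,\infty}$ and $L^\infty$, we obtain
$$\|F_0\|_\infty\lesssim h,\qquad\|F_0\|_{-1,2}\lesssim h^2,\qquad\|F_0\|_{C^{-1/2}}\lesssim h^{3/2}+h\|u\|_\infty^{1/2}. \tag{22}$$

**Lemma 10.** *Put $\mu=1+\|s\|/h$. Then*
$$\|u\|_{1,\infty}\le Ch+C_\kappa h^{-1/10}\big(h^2+\|e\|+\|u\|+\|s\|\big), \tag{23}$$
*and*
$$\begin{gathered}\|\nabla u\|+\|w\|+h\|P_h\nabla v\|\lesssim_\kappa h\mu,\qquad\|\dot e-s\|+\|\dot f\|\lesssim_\kappa h^2\mu,\\ \|\nabla u\|_\infty+\|w\|_\infty\lesssim_\kappa h^{9/10}\mu .\end{gathered}\tag{24}$$

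*Proof.* Add $m(u,\chi)$ to both sides of (21). Apply Lemma 1(b) to the part of the right side containing $F_0$. By (22), it contributes at most $Ch+C(h\|u\|_\infty)^{1/2}$ to $\|u\|_{1,\infty}$.

Apply Lemma 1(a) with $p=20$ to the rest, using $\|\nabla e\|_{20}\lesssim\|Ae\|$ and (16). Young's inequality then gives (23).

Taking $\chi=u$ in (21) gives $\|\nabla u\|^2\lesssim_\kappa h^2+h\|s\|$. The other bounds in (24) follow from (19), (1), Lemma 4 and (23). ∎

## 6. Proof of the Theorem for (W)

Scheme (W) is a smooth ordinary differential equation while the triangles are nondegenerate. Let $[0,t_*]\subset[0,T_\kappa]$ be the maximal interval on which the solution is $(\theta,K)$-admissible and
$$\|Ae\|\le h,\qquad\int_0^t\|s\|^2\le h^2 . \tag{25}$$
These conditions hold strictly at $t=0$, by Lemmas 6, 7, 1(a) and 2. We show that they also hold strictly at $t_*$. By (25), $\int_0^{t_*}\mu^2\lesssim1$. In Steps 1 and 2, all constants may depend on $\kappa$.

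### Step 1. The $L^2$ estimate

Take $\chi=e$ in (21). By (16),
$$a(u,e)=m(u,Ae-e)=-\|u\|^2+O(h^2+\|e\|)\|u\| .$$
By (22), Lemma 1(c) and $\|\nabla e\|^2\le\|e\|\|Ae\|$,
$$\Big|\int F\cdot\nabla e\Big|+h^2\|e\|_{1,1}\lesssim(h^2+\|e\|)\|Ae\| .$$
The time derivative of the form $M$, evaluated at $(e,e)$, is $O(\|P_h\nabla v\|\|e\|_\infty\|e\|)$. So (24) gives
$$M(s,e)=\tfrac12\tfrac d{dt}M(e,e)+O\big(\mu\|e\|(h^2+\|Ae\|)\big).$$

Combine these estimates, using $\|Ae\|\lesssim h^2+\|e\|+\|u\|$ and Young's inequality:
$$\tfrac d{dt}M(e,e)+\|u\|^2\lesssim\mu^2(h^4+\|e\|^2).$$
Gronwall's lemma and (25) yield
$$\sup_{t\le t_*}\|e\|^2+\int_0^{t_*}\|u\|^2\lesssim h^4,\qquad\sup_{t\le t_*}\|e\|_{1,2}\lesssim h^{3/2}. \tag{26}$$

### Step 2. A relative energy estimate

Let $\zeta^*$ maximize $R_0(x^*,\cdot,t)$ over tangential fields, and let $R^*(t)$ be the maximum. The quadratic part of $R_0$ in $\zeta$ is $-\frac12\|\zeta\|^2$, and its linear part has factors $[1]$. Lemma 3 gives $\|\zeta^*\|_\infty\lesssim h$.

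The equation for $\zeta$ is the corresponding equation at $x$, with the extra term $m(Nu,\phi)=O(h\|u\|\|\phi\|)$. Subtracting the two equations and using (14) gives
$$\|\zeta-\zeta^*\|\lesssim\|e\|_{1,2}+h\|u\|\lesssim h^{3/2}.$$
By (14), (16) and Lemma 8,
$$\mathcal L-R^*=\tfrac12\|u\|^2+O(h^{5/2}). \tag{27}$$

Put $\sigma=s-\dot e$ and $v^\circ=v-N\dot e=I_h(V\nu)+N\sigma+w$. By (24),
$$\|\sigma\|_{1,2}\lesssim h\mu,\qquad\|v^\circ\|_{1,2}\lesssim\mu,\qquad\|\nabla v^\circ\|_\infty\lesssim h^{-1/10}\mu .$$
We have $\dot x^*=v^\circ-r$, where $r_i=e_i(\partial_t\nu+\mathcal Hw)_i$. The field $r$ is tangential, and $\|r\|_1\lesssim h^2\mu$.

Since $\mathcal L$ is stationary in $(u,\zeta)$ and $R_0(x^*,\cdot)$ is stationary at $\zeta^*$,
$$\frac d{dt}(\mathcal L-R^*)=\delta_{N\dot e}\mathcal L+\delta^+_{v^\circ}\mathcal L-(\delta^+_{v^\circ}R_0)(x^*,\zeta^*)+(\delta_rR_0)(x^*,\zeta^*).$$
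We estimate the contributions in turn.

*Dissipation.* By (20), (24) and (26),
$$\delta_{N\dot e}\mathcal L=-M(s,s)+O(h^3\mu^2).$$

*The terms $R_0$.* At both configurations, $I_h(\nu\cdot v^\circ-V)=\sigma$. Apply (14) to the factors in (13). The gradients of $\sigma$ and $v^\circ$ change by factors $I+O(|e|+|\nabla e|)$ between the two surfaces. Hence
$$\big|(\delta^+_{v^\circ}R_0)(x,\zeta)-(\delta^+_{v^\circ}R_0)(x^*,\zeta^*)\big|\lesssim\big(\|e\|_{1,2}+\|\zeta-\zeta^*\|\big)\big(\|\sigma\|_{1,2}+h+h\|v^\circ\|_{1,2}\big)\lesssim h^{5/2}\mu .$$
Also, (13) gives $|\delta_rR_0|\lesssim h\|r\|_1\lesssim h^3\mu$.

*The terms $R_1$ and $\|u\|^2$.* By (13), $|\delta^+_{v^\circ}R_1|\lesssim h^2\mu\|u\|$. Since $\|u\|\lesssim h$,
$$\big|\delta^+_{v^\circ}\|u\|^2\big|\lesssim\|\nabla v^\circ\|_\infty\|u\|^2\lesssim h^{9/10}\mu\|u\| .$$

*The term $a(d,u)$.* Along the actual motion, $a(d,\chi)=a(e,\chi)-m(f,\chi)$. Differentiate with $\chi$ fixed, set $\chi=u$, and subtract (3) with $\eta=\dot e$. The terms $a(\dot e,u)$ cancel, leaving
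$$\delta^+_{v^\circ}a(d,u)=\int\mathcal T(v,e)\cdot\nabla u-m(\dot f,u)-\int fu\operatorname{div}v+O(\|\dot e\|\|u\|).$$
By (24) and (26), the first term is at most $C\|P_h\nabla v\|\|\nabla e\|\|\nabla u\|_\infty\lesssim h^{12/5}\mu^2$. The others are $O(h\mu\|u\|)$.

Altogether,
$$\frac d{dt}(\mathcal L-R^*)+M(s,s)\lesssim h^{12/5}\mu^2+h^{9/10}\mu\|u\| .$$
By Lemma 6 and (16), $\|u(0)\|\lesssim h^2$. Integrating in time and using (26) and (27), we obtain
$$\sup_{t\le t_*}\|u\|^2+\int_0^{t_*}\|s\|^2\lesssim_\kappa h^{12/5}. \tag{28}$$

### Step 3. Closing the argument

By (16) and (28), $\|Ae\|\lesssim_\kappa h^{6/5}$. So both inequalities in (25) are strict for small $h$. Lemma 1(a) gives $\|e\|_{1,\infty}\lesssim_\kappa h^{11/10}$, so $\|d\|_{1,\infty}<Kh$ by (4).

Finally, (19), (23) and (28) give
$$\int_0^{t_*}\|w\|_{1,\infty}\le C(1+\kappa)^{-1/8}t_*+C_\kappa h^{1/10},$$
where $C$ is independent of $\kappa$. Choose $c_*\le\varepsilon_0/(2C)$. Lemma 7 then shows that the mesh is $2\theta$-regular. All the defining conditions are strict at $t_*$, so $t_*=T_\kappa$.

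Part 1 follows from (26), (4) and admissibility.

For part 2, Lemma 9 gives $\|y-Y\|\lesssim h$. Next, $\nu\cdot(y-Y)=u+O(h^2)$ and $\|v-V\nu\|\lesssim_\kappa h\mu$, so the integral bound follows from (25) and (26).

For the energy, (27) and $R^*=O(h^2)$ give $\mathcal L=O_\kappa(h^2)$. The divergence theorem gives
$$\int\xi\cdot n=\int_\Gamma\xi\cdot\nu+O(\|d\|_1)=\mathcal W(\Gamma)+O_\kappa(h^2).$$
Since $\mathcal W_h=\mathcal L+\int\xi\cdot n$, part 2 is proved.

Here and in Section 4, the restriction $t\le T_\kappa$ was used only to apply Lemma 7. This proves part 3. ∎
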